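\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\B}{\mathbb{E}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\Sph}{\mathcal{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\dist}{\operatorname{dist}}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Banach property (T) for affine buildings]{Strong Banach property (T) for groups acting on affine buildings and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
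We prove that every discrete group acting properly and cocompactly on a thick, locally finite, irreducible affine building of dimension at least two has strong Banach property (T) with respect to all super-reflexive Banach spaces. The building may be exotic, and its type and thickness are arbitrary.

It follows that these groups have a fixed point whenever they act isometrically on a super-reflexive space. Thus the fixed point theorem conjectured by Bader, Furman, Gelander and Monod for higher rank lattices also holds for the exotic lattices of types $\widetilde A_2$, $\widetilde C_2$ and $\widetilde G_2$. We also show that the first $\ell^p$-cohomology of every such building vanishes for all $1<p<\infty$.

The proof takes the Heisenberg group estimate from Oppenheim's work on $\SL_3(\mathbb Z)$ and removes the group from it: root subgroups are replaced by averaging operations along a wall of the building.
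\end{abstract}

\maketitle

\section{Introduction}

A countable group has Kazhdan's property (T) exactly when all its isometric actions on Hilbert spaces have fixed points. Bader, Furman, Gelander and Monod \cite{BFGM} conjectured that for higher rank algebraic groups and their lattices, Hilbert spaces can be replaced by arbitrary super-reflexive Banach spaces. Over non-Archimedean fields this was proved by Lafforgue \cite{Laf08,Laf09} and Liao \cite{Liao}, as a consequence of strong Banach property (T). Over $\mathbb R$ the decisive step was Oppenheim's proof of Banach property (T) for $\SL_3(\mathbb Z)$ \cite{Opp23}, which de Laat and de la Salle \cite{dLdlS} developed into a proof of the whole conjecture. Strong Banach property (T) for $\SL_3(\mathbb R)$ was recently obtained by Yao \cite{Yao}.

A cocompact lattice in a simple group over a non-Archimedean local field acts properly and cocompactly on an affine building. In dimension at least three all irreducible affine buildings are of algebraic origin (see \cite{Weiss}). In dimension two there are also \emph{exotic} buildings, of types $\widetilde A_2$, $\widetilde C_2$ and $\widetilde G_2$, and many of them have cocompact lattices \cite{Kantor,CMSZ}. These lattices are far from arithmetic. Those of type $\widetilde A_2$ have no finite dimensional linear representation with infinite image \cite{BCL}, and some of type $\widetilde C_2$ are not residually finite \cite{TMW}. All the proofs mentioned above compute with subgroups of an ambient algebraic group, so they do not apply to exotic lattices.

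Property (T) was proved in type $\widetilde A_2$ by Cartwright, M{\l}otkowski and Steger \cite{CMS}, Pansu \cite{Pansu} and \.Zuk \cite{Zuk}, and for general thick affine buildings by Oppenheim \cite{Opp24}. The work closest to ours is that of L\'ecureux, de la Salle and Witzel \cite{LSW}. They proved that cocompact $\widetilde A_2$-lattices have strong property (T) for Hilbert spaces and that $\widetilde A_2$-buildings have no first $\ell^p$-cohomology. Their estimates are spectral and extend to Banach spaces that are suitably close to Hilbert spaces, such as $L^p$ spaces. There are also local criteria for such spaces, which need the thickness to be large in terms of the space \cite{Opp17}. To our knowledge, the fixed point property for all super-reflexive spaces was not known for any exotic lattice, and for exotic lattices of types $\widetilde C_2$ and $\widetilde G_2$ strong property (T) was open even for Hilbert spaces.

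In this paper we settle both problems, by one argument that covers every type and every thickness.

\subsection{Super-reflexive spaces and strong Banach property (T)}

A Banach space $\B$ is \emph{uniformly convex} if for every $t>0$ the midpoints of pairs of unit vectors at distance at least $t$ lie in a ball of radius less than $1$ about the origin. By Enflo's theorem, $\B$ is \emph{super-reflexive} exactly when it has an equivalent uniformly convex norm.

For a unimodular locally compact group $G$, let $\Prob_c(G)$ be the set of continuous, compactly supported probability densities on $G$. Representations are always strongly continuous. We write $\pi(h)\xi=\int h(g)\pi(g)\xi\,dg$, and $\B^{\pi(G)}$ for the space of invariant vectors. We use the following form of Lafforgue's definition.

\begin{definition}
Let $G$ be unimodular and compactly generated, with word length $|\cdot|$. It has \emph{strong Banach property (T)} with respect to a class $\mathcal E$ of Banach spaces if there is a sequence of symmetric functions $h_n\in\Prob_c(G)$ with the following property. For every $\B\in\mathcal E$ there is $\varepsilon>0$ such that, for every representation $\pi$ on $\B$ with
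$$\sup_{g\in G}e^{-\varepsilon|g|}\|\pi(g)\|<\infty,$$
the operators $\pi(h_n)$ converge in norm to a projection onto $\B^{\pi(G)}$.
\end{definition}

\subsection{Strong Banach property (T) for groups acting on affine buildings}

By a \emph{higher rank building} we mean a thick, locally finite, irreducible affine building of dimension at least $2$. Groups act on buildings continuously and by simplicial automorphisms. Our main result is the following.

\begin{theorem}\label{main}
Let $G$ be a unimodular locally compact group, for instance a discrete group, that acts properly and cocompactly on a higher rank building. Then $G$ has strong Banach property (T) with respect to the class of all super-reflexive Banach spaces.
\end{theorem}

The convergence is exponentially fast, and it is uniform over the representations on a given space that satisfy a given growth bound.

\begin{remark}
For algebraic groups, the theorems of Lafforgue and Liao cover the larger class of Banach spaces of non-trivial type. Our proof needs uniform convexity, and we do not know whether Theorem \ref{main} extends to that class for exotic buildings.
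\end{remark}

\subsection{Applications}

\paragraph{\textbf{Banach fixed point property}}
A group has \emph{property $(F_\B)$} if each of its continuous affine isometric actions on $\B$ fixes a point. Theorem \ref{main} extends the conjecture of \cite{BFGM} to all cocompact lattices of higher rank buildings.

\begin{corollary}\label{fixed}
Every group as in Theorem \ref{main} has property $(F_\B)$ for every super-reflexive Banach space $\B$.
\end{corollary}

\paragraph{\textbf{Lattices that are not cocompact}}
Following \cite{BFGM}, $G$ has \emph{property $(T_\B)$} if no isometric representation $\pi$ on $\B$ has almost invariant vectors in $\B/\B^{\pi(G)}$. This property does not require cocompactness.

\begin{theorem}\label{covolume}
Let $G$ be a discrete group acting properly on a higher rank building. Assume that $\sum_c 1/|G_c|<\infty$, where $c$ runs over representatives of the orbits of chambers. Then $G$ has property $(T_\B)$ for every super-reflexive Banach space $\B$.
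\end{theorem}

\paragraph{\textbf{Vanishing of $\ell^p$-cohomology}}
The last application involves no group. For type $\widetilde A_2$ and $\B=\mathbb R$ it is due to \cite{LSW}.

\begin{theorem}\label{lp}
Let $\Ch$ be the set of chambers of a higher rank building, let $\B$ be super-reflexive and let $1<p<\infty$. If $f:\Ch\to\B$ satisfies $\sum_{x\sim y}\|f(x)-f(y)\|^p<\infty$, where the sum is over adjacent chambers, then $f$ differs from a constant by an element of $\ell^p(\Ch;\B)$. In particular, the first $\ell^p$-cohomology of the building vanishes.
\end{theorem}

\subsection{Averaging along a wall}

The core of \cite{Opp23} is a bound for an operator of the form $XY(Z-Z')$. Here $X$ and $Y$ are averages over two generating root subgroups of the Heisenberg group, and $Z,Z'$ are averages over its center at consecutive scales. The product $XY$ is cut into many factors. Each of them commutes with $Z-Z'$ and, by uniform convexity, essentially contracts its range by a fixed amount. The resulting bound allows one to change the parameters of a product of averages at a small cost in norm, and a suitable succession of such moves gives a Cauchy sequence.

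We follow this plan. The role of $Z-Z'$ is played by the projection onto functions with mean zero on the panels lying in a wall. The role of $XY$ is played by an average that transports such functions along the wall, and we cut it at the faces of codimension two. In place of the commutator relation we use the fact that, in a finite thick generalized $m$-gon with $m\geq 3$, paths of length $4$ of the same type lie in equally many apartments. This gives exponential decay (Theorem \ref{wall}).

The moves that result are reflections in the walls of simple roots. These reflections generate the affine Weyl group, so the Hecke operators form a Cauchy sequence (Theorem \ref{convergence}). No case analysis and no bounded generation are needed.

Two further ideas come from Lafforgue \cite{Laf08,Laf09}: to prove the local estimate on a finite set, which makes it stable under small exponential growth, and to propagate it through the Weyl chamber. His fast Fourier transform argument \cite{Laf09} is also an earlier instance of cutting an average into scales. The use of spheres around an auxiliary base point in an exotic building goes back to \cite{LSW}.

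\medskip
\paragraph{\textbf{Structure of this paper}}
Notation and standard facts are collected in \S\ref{prelim}. The estimate along a wall is proved in \S\ref{wallsec} and the convergence of Hecke operators in \S\ref{convsec}. Neither section uses a group action. Theorem \ref{main} is proved in \S\ref{mainsec} and the applications in \S\ref{appsec}.

\section{Preliminaries}\label{prelim}

\subsection{Uniform convexity}

For a finite set $Y$, we write $\avg_{y\in Y}$ for the uniform average and $L^p(Y;\B)$ for the $L^p$ space of the uniform probability measure. The geometry of $\B$ enters only through the next lemma.

\begin{lemma}\label{uc}
Let $\B$ be uniformly convex and $1<p<\infty$. There is $r=r(\B,p)\in[\frac12,1)$ with the following property. Let $\xi,\eta$ be $\B$-valued random variables on a finite probability space with $\|\xi\|_p=\|\eta\|_p$. If the conditional expectation of $\eta$ given $\xi$ is zero, then
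$$\Big\|\frac{\xi+\eta}{2}\Big\|_p\leq r\|\xi\|_p.$$
\end{lemma}

\begin{proof}
Conditional expectations are contractions, so $\|\xi-\eta\|_p\geq\|\xi\|_p$. We may regard $\xi,\eta$ as elements of $L^p([0,1];\B)$, which is uniformly convex by \cite{Day}.
\end{proof}

\subsection{Affine Weyl groups}

We refer to \cite{AB} for Coxeter groups and buildings. The Weyl group $(W,S)$ of a higher rank building is the affine Weyl group of a reduced irreducible root system $\Phi$ of rank at least $2$. We view roots as linear functionals on a Euclidean space $V$. The \emph{walls} are the hyperplanes $H_{\alpha,k}=\{\alpha=k\}$ with $\alpha\in\Phi$ and $k\in\mathbb Z$. They cut $V$ into simplices called \emph{alcoves}. The reflection in $H=H_{\alpha,k}$ is
$$\sigma_H(\mathbf p)=\mathbf p-(\alpha(\mathbf p)-k)\alpha^\vee,$$
and we write $\sigma_\alpha$ when $k=0$. The group $W$ is the semidirect product of the coroot lattice $\Lambda$ and the finite Weyl group. It acts simply transitively on alcoves.

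Fix a base $\Delta$ of $\Phi$ with fundamental alcove $A_0$, so that $S$ consists of the reflections in the walls of $A_0$. Let $\ell$ be the word length on $W$. Put $\delta(wA_0,w'A_0)=w^{-1}w'$ and $\ell(a,b)=\ell(\delta(a,b))$. The function $\delta$ is $W$-invariant, and $\ell(a,b)$ is the number of walls separating $a$ from $b$. Thus, if $k_\gamma(a)$ is the integer part of $\gamma$ on the interior of $a$, then
\begin{equation}\label{length}
\ell(a,b)=\sum_{\gamma>0}|k_\gamma(a)-k_\gamma(b)|.
\end{equation}
We say that $b$ is \emph{between} $a$ and $c$ if $\ell(a,c)=\ell(a,b)+\ell(b,c)$.

\subsection{Buildings and Hecke operators}

From now on, $\Ch$ is the set of chambers of a higher rank building, $\delta:\Ch\times\Ch\to W$ is its Weyl distance and $\dist=\ell\circ\delta$. The word \emph{chamber} will always refer to the building and the word \emph{alcove} to $V$. Put
$$\Sph_w(o)=\{x\in\Ch:\delta(o,x)=w\}.$$
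A thick building whose rank $2$ residues are spherical is regular \cite{Par}. So for each $s\in S$ there is $q_s\geq2$ such that every $s$-panel has $q_s+1$ chambers. We use the following standard facts.

\begin{enumerate}
\item[(B1)] Let $x\in\Sph_w(o)$ and $s\in S$. If $\ell(ws)>\ell(w)$, all $q_s$ chambers of $\Sph_s(x)$ lie in $\Sph_{ws}(o)$. Otherwise one of them lies in $\Sph_{ws}(o)$ and the others lie in $\Sph_w(o)$.
\item[(B2)] Fix a reduced word for $w$. Then $\delta(x,y)=w$ if and only if there is a gallery of that type from $x$ to $y$, and this gallery is unique. Hence $q_w=|\Sph_w(o)|$ does not depend on $o$, and $q_w=q_{w^{-1}}$.
\item[(B3)] Let $\mathcal R$ be a residue of rank $2$ whose Weyl group has order $2m$. The graph whose vertices are the panels of $\mathcal R$ and whose edges are its chambers is a \emph{generalized $m$-gon}, that is, a bipartite graph of diameter $m$ and girth $2m$. For every $o\in\Ch$ there is a unique chamber $o'\in\mathcal R$ closest to $o$, and $\delta(o,x)=\delta(o,o')\delta(o',x)$ for all $x\in\mathcal R$.
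\end{enumerate}

The \emph{Hecke operators} act on maps $F:\Ch\to\B$ by
$$T_wF(x)=\avg_{y\in\Sph_w(x)}F(y).$$
By (B1) and (B2),
\begin{align}
T_wT_{w'}&=T_{ww'}&&\text{if }\ell(ww')=\ell(w)+\ell(w'),\label{hecke1}\\
T_wT_s&=q_s^{-1}T_{ws}+(1-q_s^{-1})T_w&&\text{if }\ell(ws)<\ell(w),\label{hecke2}
\end{align}
and the mirror image of \eqref{hecke2} holds for $T_sT_w$. In particular $T_{w^{-1}}T_{w'}$ is a linear combination of Hecke operators. Reading off its kernel gives:

\begin{enumerate}
\item[(B4)] The number of chambers $o$ with $\delta(o,x)=w$ and $\delta(o,y)=w'$ depends only on $w$, $w'$ and $\delta(x,y)$.
\end{enumerate}

\subsection{Generalized polygons}

Consider a finite generalized $m$-gon with $m\geq3$, in which vertices of the same type have the same degree. Paths are always non-backtracking. Fix a vertex $v_1$ and let $Z$ be the set of vertices at distance $m$ from it. For a neighbor $v$ of $v_1$, let $Y_v$ be the set of edges at $v$ other than $vv_1$. Each $z\in Z$ is joined to $v$ by a unique path of length $m-1$. Denote its last edge by $y(z,v)\in Y_v$.

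\begin{lemma}\label{polygon}
Let $v,\hat v$ be distinct neighbors of $v_1$. For $z\in Z$, the paths of length $m-1$ from $z$ to $v$ and to $\hat v$ start with different edges. If $z$ is uniform in $Z$, then $(y(z,v),y(z,\hat v))$ is uniform in $Y_v\times Y_{\hat v}$.
\end{lemma}

\begin{proof}
Extend both paths to $v_1$. We get two different paths of length $m$ with the same endpoints. Since the girth is $2m$, they form a $2m$-cycle, which proves the first claim.

Fix $(y,\hat y)\in Y_v\times Y_{\hat v}$. By the above, the vertices $z$ that give this pair correspond bijectively to the $2m$-cycles containing the path with edges $y,\,vv_1,\,v_1\hat v,\,\hat y$. A path of length $m+1$ lies in exactly one $2m$-cycle, because its endpoints are at distance $m-1$. So we are counting the ways to extend our path of length $4$ by $m-3$ edges beyond $\hat y$. This number does not depend on $(y,\hat y)$.
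\end{proof}

\section{Averaging operations along a wall}\label{wallsec}

In this section $\B$ is uniformly convex, $1<p<\infty$, and $r=r(\B,p)$ is the constant of Lemma \ref{uc}.

Fix a chamber $o$ and an alcove $e$. For an alcove $a$, abbreviate $\Sph_a=\Sph_{\delta(e,a)}(o)$. These finite sets partition $\Ch$. For alcoves $a,b$ and $x\in\Sph_a$, let
$$N_{a,b}(x)=\{y\in\Sph_b:\delta(x,y)=\delta(a,b)\}.$$
Define $R_{a,b}=R^o_{a,b}:L^p(\Sph_b;\B)\to L^p(\Sph_a;\B)$ by
$$R_{a,b}F(x)=\avg_{y\in N_{a,b}(x)}F(y).$$

\begin{lemma}\label{transport}
The size of $N_{a,b}(x)$ is positive and does not depend on $o$ and $x$. Moreover:
\begin{enumerate}
\item $\|R_{a,b}\|\leq1$.
\item If $b$ is between $a$ and $c$, then $R_{a,c}=R_{a,b}R_{b,c}$.
\item For every $F:\Ch\to\B$ and every $x\in\Ch$,
$$\avg_{o:\,\delta(o,x)=\delta(e,a)}R^o_{a,b}F(x)=T_{\delta(a,b)}F(x).$$
\end{enumerate}
\end{lemma}

\begin{proof}
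Suppose first that $a,b$ are $s$-adjacent and that $b$ is farther from $e$. By (B1), $s$-adjacency defines a $q_s$-to-one map from $\Sph_b$ onto $\Sph_a$. The operator $R_{a,b}$ averages over its fibers and $R_{b,a}$ is the pullback. Both are contractions.

In general, take any minimal gallery $a=a_0,\dots,a_k=b$. By (B2), the chambers $y$ with $\delta(x,y)=\delta(a,b)$ correspond to the galleries $x=x_0,\dots,x_k=y$ of the same type. Let $c_i$ be the alcove with $x_i\in\Sph_{c_i}$. By (B1), at each step $c_i$ either stays in place or crosses its panel of the prescribed type. It can reach $b$ only by moving at every step. So $y\in\Sph_b$ if and only if $x_i\in\Sph_{a_i}$ for all $i$. Given $x_{i-1}$, the number of such $x_i$ is positive and depends only on $i$. Hence $R_{a,b}=R_{a_0,a_1}\cdots R_{a_{k-1},a_k}$. This proves the first assertion, (1) and (2).

The left side of (3) is a convex combination of the values of $F$ on $\Sph_{\delta(a,b)}(x)$. By (B4) all its coefficients are equal.
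\end{proof}

Now fix a wall $H$. An alcove $a$ is \emph{outer} if it has a panel in $H$ and $H$ separates it from $e$. In that case put $\bar a=\sigma_Ha$ and
$$M_a=R_{a,\bar a}R_{\bar a,a}.$$
This is the conditional expectation on $L^p(\Sph_a;\B)$ that averages over the fibers of $\Sph_a\to\Sph_{\bar a}$. The next lemma replaces the fact that the center of the Heisenberg group commutes with the other two root subgroups.

\begin{lemma}\label{intertwine}
If $a,b$ are outer, then $R_{a,b}M_b=M_aR_{a,b}$. In particular, $R_{a,b}$ maps $\ker M_b$ into $\ker M_a$.
\end{lemma}

\begin{proof}
We have $\ell(\bar a,\bar b)=\ell(a,b)$ and $\ell(a,\bar b)=\ell(\bar a,b)=\ell(a,b)+1$. So $b$ and $\bar a$ are both between $a$ and $\bar b$, while $a$ and $\bar b$ are both between $\bar a$ and $b$. By Lemma \ref{transport}(2),
\[
R_{a,b}R_{b,\bar b}R_{\bar b,b}=R_{a,\bar a}R_{\bar a,\bar b}R_{\bar b,b}=R_{a,\bar a}R_{\bar a,a}R_{a,b}.\qedhere
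\]
\end{proof}

Next we show that one step across a well placed face contracts the kernel by a fixed factor.

\begin{lemma}\label{gain}
Let $\tau\subset H$ be a face of codimension $2$ that lies in $2m$ alcoves, with $m\geq3$. Let $a,b$ be the two outer alcoves containing $\tau$, and let $g$ be the alcove containing $\tau$ that is closest to $e$. If $\ell(g,b)=2$, then
$$\|R_{a,b}F\|_p\leq r\|F\|_p\qquad\text{for all }F\in\ker M_b.$$
\end{lemma}

\begin{proof}
The alcoves containing $\tau$ are the edges of a $2m$-cycle, and $H$ cuts this cycle into two halves. We can number the alcoves cyclically as $c_0,\dots,c_{2m-1}$ so that
$$g=c_0,\qquad \bar b=c_1,\qquad b=c_2,\qquad a=c_{m+1}.$$
Let $J\subset S$ consist of the types of the panels containing $\tau$. By (B3), the $J$-residues $\mathcal R$ of the chambers of $\Sph_g$ partition $\Sph_a$ into parts of equal size, and likewise $\Sph_b$.

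Fix such an $\mathcal R$ and view it as a generalized $m$-gon. Its chamber closest to $o$ is an edge $v_0v_1$, where $v_1$ has the type of the panel shared by $c_0$ and $c_1$. We use the notation of Lemma \ref{polygon}. By (B3):
\begin{itemize}
\item $\Sph_b\cap\mathcal R$ is the disjoint union of the sets $Y_v$, where $v\neq v_0$ is a neighbor of $v_1$. These sets are fibers of $\Sph_b\to\Sph_{\bar b}$, so $F$ has mean zero on each of them.
\item $\Sph_a\cap\mathcal R$ consists of the last edges of the paths of length $m$ that begin with $v_1,v_0$. So it is parametrized by $Z$: to $z\in Z$ corresponds the first edge $x(z)$ of the shortest path from $z$ to $v_0$.
\end{itemize}
A chamber $y$ satisfies $\delta(x(z),y)=\delta(a,b)$ if and only if it is the last edge of a path of length $m-1$ that starts at $z$ with an edge other than $x(z)$. Such a path ends at a vertex of the type of $v_0$, so if $y\in Y_v$ it ends at $v$. By the first claim of Lemma \ref{polygon} we get
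\begin{equation}\label{trace}
R_{a,b}F(x(z))=\avg_{v\neq v_0}F(y(z,v)).
\end{equation}

By thickness, $v_1$ has at least two neighbors other than $v_0$. Choose $\mathcal R$ uniformly. Then choose, uniformly and independently, a vertex $z\in Z$ and an ordered pair $(v,\hat v)$ of distinct such neighbors. Put
$$\xi=F(y(z,v)),\qquad\eta=F(y(z,\hat v)).$$
By Lemma \ref{polygon}, both $y(z,v)$ and $y(z,\hat v)$ are uniform in $\Sph_b$, so $\|\xi\|_p=\|\eta\|_p=\|F\|_p$. By the same lemma, given $\mathcal R$, $v$, $\hat v$ and $y(z,v)$, the chamber $y(z,\hat v)$ is uniform in $Y_{\hat v}$. So the conditional expectation of $\eta$ given $\xi$ is zero. Finally, $x(z)$ is uniform in $\Sph_a$, and by \eqref{trace} the conditional expectation of $\frac12(\xi+\eta)$ given $(\mathcal R,z)$ is $R_{a,b}F(x(z))$. Lemma \ref{uc} now gives the result.
\end{proof}

We will apply this lemma many times along a long segment of $H$.

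\begin{definition}\label{pair}
Let $n\geq1$. A pair $(u,s)\in W\times S$ is a \emph{wall pair of depth $n$} if there are
\begin{itemize}
\item distinct non-orthogonal roots $\alpha,\beta$ in some base $\Delta'$ of $\Phi$,
\item a vector $\mu\in\Lambda$ with $\alpha(\mu)=0$ and $\beta(\mu)=n$,
\item an integer $k$ and an alcove $a\subset\{\alpha\leq k\}$ whose $s$-panel lies in $H=H_{\alpha,k}$,
\end{itemize}
such that $u=\delta(a,b)$, where $b=a+\mu$.
\end{definition}

\begin{observation}\label{inverse}
In this situation the $s$-panel of $b$ also lies in $H$. Hence $us=\delta(a,\sigma_Hb)=su$, and this element has length $\ell(u)+1$. Moreover $(u^{-1},s)$ is a wall pair of depth $n$, as one sees by using $-\Delta'$, $-\alpha$, $-\beta$, $-\mu$, $-k$ and the alcove $\sigma_Hb$.
\end{observation}

\begin{lemma}\label{chain}
There is $C_0$, depending only on $\Phi$, with the following property. In the situation of Definition \ref{pair}, there is an alcove $e$ with $\ell(e,a)\leq C_0\ell(u)$ for which $a,b$ are outer and, for every chamber $o$,
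$$\|R_{a,b}F\|_p\leq r^n\|F\|_p\qquad\text{for all }F\in\ker M_b.$$
\end{lemma}

\begin{proof}
In this proof positivity of roots refers to $\Delta'$. Choose a point $\mathbf p$ in the relative interior of the panel $a\cap H$ such that the segment $I=[\mathbf p,\mathbf p+\mu]\subset H$ meets no face of codimension at least $3$ in $V$. A generic point has this property.

\textbf{Step 1 (Choice of $e$).}
Apply $\sigma_\beta$ to a large strictly dominant vector. We get $\zeta\in V$, depending only on $\Delta'$ and $\beta$, with $\beta(\zeta)\leq-1$ and $\gamma(\zeta)\geq1$ for all positive $\gamma\neq\beta$. Let $e$ be an alcove containing
$$\mathbf e=\mathbf p+(1+\ell(u))\zeta.$$
By \eqref{length}, $\ell(e,a)\leq C_0\ell(u)$, and $|\gamma(\mu)|\leq\ell(u)$ for all roots $\gamma$. Hence
\begin{equation}\label{sign}
\gamma(\mathbf e-\mathbf p')\text{ has the sign of }\gamma(\zeta)\qquad\text{for all }\mathbf p'\in I,\ \gamma\in\Phi.
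\end{equation}
In particular $\alpha(\mathbf e)>k$. So every alcove in $\{\alpha\leq k\}$ with a panel in $H$ is outer.

\textbf{Step 2 (Factorization).}
The segment $I$ passes through the interiors of a sequence of panels in $H$. Let $a=a_0,a_1,\dots,a_N=b$ be the corresponding outer alcoves. A wall other than $H$ meets $I$ at most once, so it separates $a_{i-1}$ from $a_i$ for at most one $i$. By Lemma \ref{transport},
$$R_{a,b}=R_{a_0,a_1}\cdots R_{a_{N-1},a_N}.$$
The $i$-th factor is a contraction, and it maps $\ker M_{a_i}$ into $\ker M_{a_{i-1}}$ by Lemma \ref{intertwine}. It remains to find $n$ factors to which Lemma \ref{gain} applies.

\textbf{Step 3 (The contracting factors).}
The function $\beta$ takes an integer value at exactly $n$ points of $I$, none of which is an endpoint. Let $\mathbf p'$ be one of them. It lies in the relative interior of a face $\tau$ of codimension $2$, shared by some $a_{i-1}$ and $a_i$. Every root in $\Psi=\Phi\cap\operatorname{span}(\alpha,\beta)$ is an integer combination of $\alpha$ and $\beta$. So the walls through $\mathbf p'$ are exactly the hyperplanes $\{\gamma=\gamma(\mathbf p')\}$ with $\gamma\in\Psi$. Since $\alpha$ and $\beta$ are not orthogonal, there are $m\geq3$ of them.

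Taking $\mathbf p'$ as the origin, identify the alcoves containing $\tau$ with the Weyl chambers of $\Psi$, and let $c=\{\alpha>0,\beta>0\}$. Since $\alpha(\mu)=0$ and $\beta(\mu)>0$, the alcove $a_i$ is $\sigma_\alpha c$. By \eqref{sign}, the alcove closest to $e$ is $\sigma_\beta c$. These two are at distance $2$, so Lemma \ref{gain} applies to $R_{a_{i-1},a_i}$.
\end{proof}

Averaging over $o$ turns this into a statement on Hecke operators.

\begin{theorem}\label{wall}
Let $(u,s)$ be a wall pair of depth $n$. There is $w\in W$ with $\ell(w)\leq C_0\ell(u)$, and for every chamber $o$ there is an operator
$$U_o:L^p(\Sph_{wu}(o);\B)\to L^p(\Sph_w(o);\B),$$
such that:
\begin{enumerate}
\item $\|U_o\|\leq4r^n$, and $U_o$ vanishes on constant maps.
\item $U_o$ is given by a scalar kernel $U_o(x,y)$ that is invariant under type-preserving automorphisms acting on the triple $(o,x,y)$.
\item For every $F:\Ch\to\B$ and every $x\in\Ch$,
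$$(T_u-T_{us})F(x)=\avg_{o:\,\delta(o,x)=w}U_oF(x).$$
\end{enumerate}
\end{theorem}

\begin{proof}
Take $e$ from Lemma \ref{chain}. Put $w=\delta(e,a)$, $q=q_s$ and
$$U_o=\frac{q}{q-1}R_{a,b}(\mathrm{Id}-M_b).$$
Then (2) is clear, and (1) follows from Lemma \ref{chain} and $q\geq2$.

For $y\in\Sph_b$, the $s$-panel of $y$ consists of the fiber of $y$ in $\Sph_b$ and one chamber of $\Sph_{\bar b}$. So on $\Sph_b$ we have
$$T_sF=M_bF-q^{-1}F+q^{-1}R_{b,\bar b}F.$$
Applying $R_{a,b}$ and rearranging,
$$R_{a,b}(\mathrm{Id}-M_b)F=(1-q^{-1})R_{a,b}F-R_{a,b}T_sF+q^{-1}R_{a,\bar b}F.$$
By Lemma \ref{transport}(3), the average of the right side over $o$ is
$$(1-q^{-1})T_uF-T_uT_sF+q^{-1}T_{us}F=(1-q^{-1})(T_u-T_{us})F.$$
This proves (3).
\end{proof}

\section{Convergence of the Hecke operators}\label{convsec}

In each application, Theorem \ref{wall} will be used to verify the following conditions.

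\begin{definition}
Let $K\geq1$, $\varepsilon\geq0$ and $\frac12\leq r<1$. Let $\M$ be a Banach space of maps $\Ch\to\B$ that is preserved by the Hecke operators. We call $\M$ \emph{$(K,\varepsilon,r)$-admissible} if
\begin{enumerate}
\item[(A1)] $\|T_w\|\leq Ke^{\varepsilon\ell(w)}$ for every $w\in W$,
\item[(A2)] $\|T_u-T_{us}\|\leq Ke^{\varepsilon\ell(u)}r^n$ for every wall pair $(u,s)$ of depth $n$.
\end{enumerate}
\end{definition}

For each $\alpha\in\Delta$ fix $\mu_\alpha\in\Lambda$ with $\alpha(\mu_\alpha)=0$ and $\beta(\mu_\alpha)\geq1$ for all $\beta\in\Delta\setminus\{\alpha\}$. Then $\gamma(\mu_\alpha)\geq1$ for every positive root $\gamma\neq\alpha$. Put
$$\nu=2\sum_{\alpha\in\Delta}\mu_\alpha,\qquad L=\sum_{\gamma>0}\gamma(\nu),\qquad t_n=\delta(A_0,A_0+n\nu).$$
Since the rank is at least $2$, each $\nu-\mu_\alpha$ is strictly dominant.

\begin{theorem}\label{convergence}
Let $\M$ be $(K,\varepsilon,r)$-admissible and assume that $\theta=re^{\varepsilon L}<1$. There is a bounded operator $\Pi$ on $\M$, whose image consists of constant maps, such that
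$$\|T_{t_n}-\Pi\|+\|T_{t_n^{-1}}-\Pi\|\leq C\theta^n\qquad\text{for all }n\geq1.$$
The constant $C$ depends only on $K$, $\varepsilon$, $r$ and $\Phi$.
\end{theorem}

\begin{proof}
For alcoves $a,b$ write $T(a,b)=T_{\delta(a,b)}$. Write $a\leq b$ if $k_\gamma(a)\leq k_\gamma(b)$ for all $\gamma>0$. By \eqref{length} and \eqref{hecke1},
\begin{equation}\label{order}
T(a,c)=T(a,b)T(b,c),\quad T(c,a)=T(c,b)T(b,a)\qquad\text{if }a\leq b\leq c.
\end{equation}
Call two alcoves $d,d'$ \emph{equivalent} if
\begin{align*}
\|T(A_0,d+n\nu)-T(A_0,d'+n\nu)\|&=O(\theta^n),\\
\|T(d+n\nu,A_0)-T(d'+n\nu,A_0)\|&=O(\theta^n),
\end{align*}
with constants depending only on $K,\varepsilon,r,\Phi,d,d'$. By (A1) it suffices to check this for large $n$. We will show that all alcoves are equivalent.

\textbf{Step 1 (Reflection moves).}
Let $d$ be an alcove and $\alpha\in\Delta$. Put $k=k_\alpha(d)+1$ and $H=H_{\alpha,k}$. We claim that $d$ is equivalent to $d'=\sigma_Hd$.

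Take an alcove $b\subset\{\alpha\leq k\}$ with a panel in $H$, say of type $s$. Then $k_\alpha(b)=k_\alpha(d)$. After translating $b$ by a large multiple of $-\mu_\alpha$, we may assume that $b\leq d$. Put $b'=\sigma_Hb$. We have $b\leq b'$, since only $H$ separates them. We also have $b'\leq d'$. Indeed $k_\alpha(b')=k_\alpha(d')=k$, and for a positive root $\gamma\neq\alpha$ the function $\gamma\circ\sigma_H$ is a positive root plus an integer, because $\alpha$ is simple.

Let $b_n,b_n',d_n,d_n'$ be the translates of $b,b',d,d'$ by $n\nu$, and put $a_n=b_n-n\mu_\alpha$. As $\nu-\mu_\alpha$ is strictly dominant, for large $n$ we have
$$A_0\leq a_n\leq b_n\leq d_n\qquad\text{and}\qquad A_0\leq a_n\leq b_n'\leq d_n'.$$
Put $u=\delta(a_n,b_n)$, so that $\delta(a_n,b_n')=us$. Since $\Phi$ is irreducible of rank at least $2$, some $\beta\in\Delta\setminus\{\alpha\}$ is not orthogonal to $\alpha$. So $(u,s)$ is a wall pair of depth $n\beta(\mu_\alpha)\geq n$. Using \eqref{order} and $\delta(b',d')=\delta(b,d)$, we get
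$$T(A_0,d_n)-T(A_0,d_n')=T(A_0,a_n)\,(T_u-T_{us})\,T(b,d).$$
By (A1) and (A2), the norm of this operator is at most $K^3e^{\varepsilon\ell(A_0,d_n)}r^n$. This is $O(\theta^n)$, because $\ell(A_0,d_n)\leq\ell(A_0,d)+nL$. By Observation \ref{inverse}, the same bound holds for
$$T(d_n,A_0)-T(d_n',A_0)=T(d,b)\,(T_{u^{-1}}-T_{u^{-1}s})\,T(a_n,A_0).$$

\textbf{Step 2 (The moves generate $W$).}
Apply Step 1 twice with the same $\alpha$. This reflects $d$ first in $H_{\alpha,k}$ and then in $H_{\alpha,k+1}$, so $d$ is equivalent to $d+\alpha^\vee$. The simple coroots generate $\Lambda$, so every alcove is equivalent to all its $\Lambda$-translates. Since $\sigma_\alpha d$ is a $\Lambda$-translate of $\sigma_Hd$, every alcove $d$ is also equivalent to $\sigma_\alpha d$. Now $\Lambda$ and the $\sigma_\alpha$ with $\alpha\in\Delta$ generate $W$, and hence all alcoves are equivalent.

\textbf{Step 3 (The limit).}
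Since $A_0$ is equivalent to $A_0+\nu$, the sequences $T_{t_n}$ and $T_{t_n^{-1}}$ converge at rate $O(\theta^n)$. Call their limits $\Pi$ and $\Pi'$. Let $s\in S$. Since $A_0$ is equivalent to $sA_0$, we also have $T_{t_ns}\to\Pi$ and $T_{st_n^{-1}}\to\Pi'$. By \eqref{hecke1} and \eqref{hecke2}, $T_{t_n}T_s$ is a convex combination of $T_{t_n}$ and $T_{t_ns}$. Hence $\Pi T_s=\Pi$, and in the same way $T_s\Pi'=\Pi'$.

It follows that $\Pi T_w=\Pi$ and $T_w\Pi'=\Pi'$ for all $w\in W$. Passing to the limit gives $\Pi=\Pi\Pi'=\Pi'$. Finally, a map fixed by $T_s$ is constant on each $s$-panel. So a map fixed by all the $T_s$ is constant.
\end{proof}

\section{Strong Banach property (T) for groups acting on affine buildings}\label{mainsec}

Let $G$ be a unimodular locally compact group acting properly on the building by type-preserving automorphisms. The stabilizers $G_c$ of chambers are compact and open. Let $\D\subset\Ch$ be a set of orbit representatives, and let $\omega_c$ be the reciprocal of the Haar measure of $G_c$. We assume that $\sum_{c\in\D}\omega_c$ is finite, which is automatic for cocompact actions. We scale the Haar measure so that this sum is $1$.

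The next lemma is the usual mass transport principle. It is the reason for assuming unimodularity.

\begin{lemma}\label{mass}
For every $G$-invariant function $\varphi:\Ch\times\Ch\to[0,\infty)$,
$$\sum_{x\in\D}\omega_x\sum_{o\in\Ch}\varphi(o,x)=\sum_{o\in\D}\omega_o\sum_{x\in\Ch}\varphi(o,x).$$
\end{lemma}

\begin{proof}
The left side equals $\sum_{o,x\in\D}\omega_o\omega_x\int_G\varphi(go,x)\,dg$. The right side is the same expression with $\varphi(o,gx)=\varphi(g^{-1}o,x)$ in place of $\varphi(go,x)$.
\end{proof}

Let $\pi$ be a representation of $G$ on $\B$. A map $F:\Ch\to\B$ is \emph{equivariant} if $F(gx)=\pi(g)F(x)$. The Hecke operators preserve equivariance. We pass between vectors and equivariant maps by
$$J\xi(y)=\sum_{d\in\D}\omega_d\int_{\{g:\,gd=y\}}\pi(g)\xi\,dg,\qquad QF=\sum_{c\in\D}\omega_cF(c).$$
Thus $J\xi(y)$ is the average of $\pi(g)\xi$ over a coset of a stabilizer. Substituting the definitions gives $QT_wJ=\pi(m_w)$, where
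$$m_w(g)=\frac1{q_w}\sum_{c,d\in\D}\omega_c\omega_d\,\mathbf 1_{\{\delta(c,gd)=w\}}.$$
The function $m_w$ is a probability density, and $m_w(g^{-1})=m_{w^{-1}}(g)$. So $h_n=\frac12(m_{t_n}+m_{t_n^{-1}})$ is symmetric, and
\begin{equation}\label{hn}
\pi(h_n)=\tfrac12\,Q\,(T_{t_n}+T_{t_n^{-1}})\,J.
\end{equation}
If $\D$ is finite, then $h_n\in\Prob_c(G)$.

\begin{proof}[Proof of Theorem \ref{main}]
Assume first that $G$ preserves types. Changing the norm of $\B$ to an equivalent one multiplies $\|\pi(g)\|$ by a bounded factor, so we may assume that $\B$ is uniformly convex. Put $r=r(\B,2)$.

Fix $c_0\in\D$. By the \v{S}varc--Milnor lemma, $G$ is compactly generated and $|g|$ is at most a constant times $1+\dist(c_0,gc_0)$. It therefore suffices to treat representations with
$$\|\pi(g)\|\leq K_0e^{\varepsilon\dist(c_0,gc_0)},$$
where $K_0$ is arbitrary and $\varepsilon>0$ is fixed so that
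\begin{equation}\label{eps}
re^{(2C_0+1)\varepsilon L}<1.
\end{equation}
Below, $K_1$ and $K_2$ depend only on $K_0$, $\varepsilon$ and the action on the building.

For $x\in\Ch$ define a norm on $\B$ by
$$\|\xi\|_x=\sup\{\|\pi(g^{-1})\xi\|:g\in G,\ g^{-1}x\in\D\}.$$
Then $\|\pi(g)\xi\|_{gx}=\|\xi\|_x$. If $g^{-1}x$ and $h^{-1}y$ lie in $\D$, then $\dist(c_0,g^{-1}hc_0)\leq\dist(x,y)+2\operatorname{diam}\D$. Hence
\begin{equation}\label{norms}
\|\xi\|_x\leq K_1e^{\varepsilon\dist(x,y)}\|\xi\|_y\quad(x,y\in\Ch),\qquad\|\xi\|\leq\|\xi\|_o\leq K_1\|\xi\|\quad(o\in\D).
\end{equation}

Let $\M$ be the Banach space of equivariant maps, with the norm $\|F\|=\sum_{c\in\D}\omega_c\|F(c)\|_c$. The operators $J$ and $Q$ are bounded. For all $y\in\Ch$ we have $\|F(y)\|_y\leq\|F\|/\min_{\D}\omega_c$, and therefore
\begin{equation}\label{growth}
\|F(y)\|_x\leq K_2e^{\varepsilon\dist(x,y)}\|F\|\qquad(x,y\in\Ch).
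\end{equation}
This gives (A1).

For (A2), let $(u,s)$ be a wall pair of depth $n$, and take $w$ and $U_o$ from Theorem \ref{wall} with $p=2$. For $F\in\M$, put $\varphi(o,x)=q_w^{-1}\|U_oF(x)\|_o$ if $\delta(o,x)=w$, and $\varphi(o,x)=0$ otherwise. By Theorem \ref{wall}(2), $\varphi$ is $G$-invariant. We obtain
\begin{align*}
\|(T_u-T_{us})F\|
&\leq K_1e^{\varepsilon\ell(w)}\sum_{x\in\D}\omega_x\sum_{o\in\Ch}\varphi(o,x)\\
&=K_1e^{\varepsilon\ell(w)}\sum_{o\in\D}\omega_o\avg_{x\in\Sph_w(o)}\|U_oF(x)\|_o\\
&\leq K_1^2e^{\varepsilon\ell(w)}\max_{o\in\D}\|U_oF\|_{L^2(\Sph_w(o);\B)}\\
&\leq4K_1^2K_2\,e^{\varepsilon(\ell(w)+\ell(wu))}r^n\|F\|.
\end{align*}
The first line uses Theorem \ref{wall}(3) and \eqref{norms}, the second Lemma \ref{mass}, the third \eqref{norms}, and the last Theorem \ref{wall}(1) and \eqref{growth}. Note that Theorem \ref{wall} is applied to the original norm of $\B$, so $r$ does not depend on $K_0$.

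Since $\ell(w)+\ell(wu)\leq(2C_0+1)\ell(u)$, the space $\M$ is $(K,(2C_0+1)\varepsilon,r)$-admissible for some $K$. By \eqref{eps}, Theorem \ref{convergence} applies. By \eqref{hn}, the operators $\pi(h_n)$ converge exponentially fast to $P=Q\Pi J$. For each $\xi$ the map $\Pi J\xi$ is constant and equivariant, so its value $P\xi$ is an invariant vector. Every $\pi(h_n)$ fixes the invariant vectors. Hence $P$ is a projection onto $\B^{\pi(G)}$.

For a general $G$, let $G^0$ be the type-preserving subgroup, which is open and of finite index. Construct $h_n$ and $P$ for $G^0$. Let $\lambda$ be the uniform measure on a set of representatives of $G/G^0$, and let $\check\lambda$ be its image under inversion. The functions $\lambda*h_n*\check\lambda\in\Prob_c(G)$ are symmetric, and their images under $\pi$ converge to $\pi(\lambda)P\pi(\check\lambda)$. This operator takes values in $\B^{\pi(G)}$ and is the identity there.
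\end{proof}

\section{Applications}\label{appsec}

\subsection{Banach fixed point property}

The following deduction is Lafforgue's \cite{Laf09}.

\begin{proof}[Proof of Corollary \ref{fixed}]
Let $G$ act on $\B$ by affine isometries $g\cdot\xi=\pi_0(g)\xi+c(g)$. We regard $\B$ as a real space. On the super-reflexive space $\B\oplus\mathbb R$, put
$$\pi(g)(\xi,t)=(\pi_0(g)\xi+t\,c(g),\,t).$$
The norm $\|\pi(g)\|$ grows at most linearly in $|g|$, so Theorem \ref{main} applies to $\pi$. The vectors $\pi(h_n)(0,1)$ all have last coordinate $1$. Their limit is therefore an invariant vector of the form $(\xi,1)$, and $\xi$ is a fixed point.
\end{proof}

\subsection{Lattices that are not cocompact}

\begin{proof}[Proof of Theorem \ref{covolume}]
Let $\pi$ be an isometric representation on $\B$. By \cite[Proposition 2.3]{BFGM}, $\B$ has an equivalent uniformly convex norm that is $\pi$-invariant, and we use this norm. Put $r=r(\B,2)$.

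Assume first that $G$ preserves types, and use the notation of \S\ref{mainsec}. Let $\M$ be the space of equivariant maps with $\|F\|^2=\sum_{c\in\D}\omega_c\|F(c)\|^2<\infty$. The operators $J$ and $Q$ are contractions. By Lemma \ref{mass}, for every $w\in W$,
$$\sum_{o\in\D}\omega_o\avg_{y\in\Sph_w(o)}\|F(y)\|^2=\|F\|^2.$$
So $\|T_w\|\leq1$ by Jensen's inequality. For a wall pair of depth $n$, Theorem \ref{wall}, Jensen's inequality and Lemma \ref{mass} give
$$\|(T_u-T_{us})F\|^2\leq\sum_{o\in\D}\omega_o\|U_oF\|_2^2\leq(4r^n)^2\|F\|^2.$$
Thus $\M$ is $(4,0,r)$-admissible. As before, $\pi(h_n)$ converges in norm to a projection onto $\B^{\pi(G)}$, where the $h_n$ are now probability measures whose support may be infinite. The last paragraph of the proof of Theorem \ref{main} removes the assumption on types.

Consequently some probability measure $h$ on $G$ acts on $\B/\B^{\pi(G)}$ with norm at most $\frac12$. If this quotient had a sequence of almost invariant unit vectors, then by dominated convergence the norm would be $1$.
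\end{proof}

\subsection{Vanishing of \texorpdfstring{$\ell^p$}{lp}-cohomology}

\begin{proof}[Proof of Theorem \ref{lp}]
We may assume that $\B$ is uniformly convex and that $f\notin\ell^p(\Ch;\B)$. Put $r=r(\B,p)$. For $F:\Ch\to\B$ write $\|dF\|_p^p=\sum_{x\sim y}\|F(x)-F(y)\|^p$, summing over ordered pairs. The counting measure on $\Ch$ is stationary for every $T_s$. So (B2) and Minkowski's inequality along galleries give
\begin{equation}\label{gradient}
\Big(\sum_{o\in\Ch}\avg_{y\in\Sph_w(o)}\|F(y)-F(o)\|^p\Big)^{1/p}\leq\ell(w)\|dF\|_p.
\end{equation}

Let $\M=\ell^p(\Ch;\B)\oplus\mathbb Rf$, with the norm $\|F_0+tf\|=\|F_0\|_p+|t|$. There is $C$ with $\|dF\|_p\leq C\|F\|$ for all $F\in\M$. By \eqref{gradient}, the map $T_wF-F$ lies in $\ell^p(\Ch;\B)$ and has norm at most $C\ell(w)\|F\|$. So $T_w$ preserves $\M$, and $\|T_w\|\leq1+C\ell(w)$.

Let $(u,s)$ be a wall pair of depth $n$, and take $w$ and $U_o$ from Theorem \ref{wall}. Since $U_o$ vanishes on constants, Jensen's inequality and \eqref{gradient} give
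$$\sum_{x\in\Ch}\|(T_u-T_{us})F(x)\|^p\leq\sum_{o\in\Ch}\|U_o(F-F(o))\|_p^p\leq\big(4r^n\ell(wu)\|dF\|_p\big)^p.$$
As $\ell(wu)\leq(C_0+1)\ell(u)$, for every $\varepsilon>0$ the space $\M$ is $(K,\varepsilon,r)$-admissible for some $K$. By Theorem \ref{convergence}, $T_{t_n}f$ converges in $\M$ to a constant map. Each $T_{t_n}f$ lies in the closed affine subspace $f+\ell^p(\Ch;\B)$, and hence so does this constant map.
\end{proof}

\end{document}
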